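\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\Tam}{\mathcal{T}_n^{(m)}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Ht}{\widetilde{H}}
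\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Tamari intervals and derived trivariate coinvariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haiman's resolution of the diagonal coinvariants in two sets of variables makes sense, as a complex, in any number of sets of variables. We prove that for three sets its Euler characteristic satisfies the formula on $m$-Tamari intervals which Bergeron and Pr\'eville-Ratelle conjectured for the coinvariants. For $m=1$, the alternating sum of the dimensions of its homology groups is Haiman's number $2^n(n+1)^{n-2}$. We deduce that the number of $m$-Tamari intervals is a virtual Hilbert polynomial of the smoothable punctual Hilbert scheme of $\CC^3$.
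\end{abstract}

\maketitle

\section{Introduction}

The $m$-Tamari lattice $\Tam$ is an order on the $m$-ballot paths of size $n$, which for $m=1$ is the usual Tamari lattice. It has
\begin{equation}
\label{eq:intervals}
\frac{m+1}{n(mn+1)}\binom{(m+1)^2n+m}{n-1}
\end{equation}
intervals. This is due to Chapoton \cite{Chap} for $m=1$ and to Bousquet-M\'elou, Fusy and Pr\'eville-Ratelle \cite{BFP} in general. When the upper path is labelled as a parking function, Bousquet-M\'elou, Chapuy and Pr\'eville-Ratelle \cite{BCP} showed that the count becomes
\begin{equation}
\label{eq:labelled}
(m+1)^n(mn+1)^{n-2}.
\end{equation}

Both numbers also arise in algebra. For $m=1$, Haiman \cite{Hai94} found them experimentally in the diagonal coinvariant ring of $\Sn$ in three sets of variables: \eqref{eq:labelled} as its dimension and \eqref{eq:intervals} as the dimension of its alternating part. Bergeron and Pr\'eville-Ratelle \cite{BPR} introduced the $m$-Tamari lattices in order to extend this observation. They conjectured a formula for the graded character of the higher trivariate coinvariants, in which an interval is weighted by its \emph{distance} and by the statistic $\dinv$. This conjecture motivates much of the later work on the subject, such as the rise-contact involution of Pons \cite{Pons}, the study of triangular partitions in \cite{LMP}, and the stable Tamari lattice \cite{Stable}.

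In two sets of variables, the corresponding formula is a theorem. Haiman \cite{Hai02} computed the character from a resolution coming from the Hilbert scheme of the plane, and the shuffle theorem \cite{CM18,Mel} turned it into a sum over paths. In three sets of variables, the geometric properties behind this method are false, as Ercan \cite{Ercan} recently showed. One of his examples even rules out the literal conjecture for large $m$ (see Remark~\ref{rem:ercan}). So the question is: which trivariate object do Tamari intervals count?

This paper gives an answer for all $m$ and $n$. We write down Haiman's complex in any number of sets of variables. Its homology is finite dimensional and its $0$-th homology is the space of coinvariants, so we speak of \emph{derived coinvariants}. In two sets of variables there is no higher homology. We prove that in three sets of variables the formulas of Haiman and of Bergeron and Pr\'eville-Ratelle hold exactly for the alternating sum of all the homology groups.

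The proof has two independent halves. The algebraic half shows that setting one grading parameter to $1$ removes one set of variables, and leaves a quotient of two characters. This brings us back to the plane, where Haiman's theorems apply. The combinatorial half shows that the same quotient enumerates Tamari intervals. It relies on the grafting trees of \cite{Pons}, which make the distance a sum of local terms, and on a formula of Carlsson and Mellit \cite{CM25}.

Section~\ref{sec:intervals} recalls the statistics on intervals and translates grafting trees into flows. In Section~\ref{sec:derived}, we define the derived coinvariants and state our main result, Theorem~\ref{thm:main}. Section~\ref{sec:reduction} contains the algebraic half of the proof, Theorem~\ref{thm:reduction}. Section~\ref{sec:series} contains the combinatorial half, Theorem~\ref{thm:series}, which also refines the rise-contact symmetry by $\dinv$. Section~\ref{sec:hilb} transfers the main result to the Hilbert scheme of $\CC^3$. There we obtain the degree of the punctual Hilbert scheme for $n\le 11$, and the alternating part of the original conjecture for $n\le7$ and $m$ large.

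\begin{Remark}
Several ideas are borrowed from other contexts. Proposition~\ref{prop:polynomial} is close in spirit to the factorization lemma of Okounkov \cite[Section 5.3]{Oko}. Lowering the dimension with a tautological section is familiar in Donaldson--Thomas theory \cite{CK}. The computation of Section~\ref{sec:series} was guided by the continued fractions of Bouttier and Guitter \cite{BG} and by the noncommutative symmetric functions of Fomin and Greene \cite{FG}.
\end{Remark}

\section{Tamari intervals}
\label{sec:intervals}

\subsection{Definition}

An integer $m\ge1$ is fixed until Section~\ref{sec:hilb}.

\begin{Definition}
An \emph{$m$-ballot path} of size $n$ goes from $(0,0)$ to $(mn,n)$ by unit vertical and horizontal steps inside the region $my\ge x$. We identify it with its \emph{area vector} $(a_1,\dots,a_n)$, where $a_i$ is the value of $my-x$ at the start of the $i$-th vertical step. Area vectors are characterized by $a_1=0$ and $0\le a_{i+1}\le a_i+m$.

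A \emph{rotation} picks $i\geq 2$ with $a_i<a_{i-1}+m$ and adds $1$ to $a_i,\dots,a_j$, where $j\ge i$ is maximal such that $a_{i+1},\dots,a_j$ all exceed $a_i$. Rotations are the cover relations of $\Tam$.
\end{Definition}

\begin{Definition}
Let $I=[\alpha,\beta]$ be an interval of $\Tam$.
\begin{itemize}
\item The \emph{distance} $\dist(I)$ is the length of a longest chain from $\alpha$ to $\beta$.
\item The \emph{rise partition} $\mathbf R(I)$ lists the lengths of the maximal vertical runs of $\beta$.
\item Let $(a_i)$ be the area vector of $\alpha$. Put $i<j$ in the same class if $a_i=a_j$ and $a_k\ge a_i$ for $i<k<j$. The \emph{contact partition} $\mathbf C(I)$ lists the sizes of the classes. We write $c_0(I)$ for the size of the class of $1$, and $\mathbf C^*(I)$ for the list of the other sizes.
\end{itemize}
\end{Definition}

Both $\mathbf R(I)$ and $\mathbf C(I)$ are partitions of $n$. Their parts are the non-zero $m$-rises and $m$-contacts of \cite{Pons}, see Proposition~5.2 there. Our running example is $m=n=2$. The lattice is then the chain $00<01<02$. The interval $[00,02]$ has distance $2$ and $\mathbf R=\mathbf C=(2)$.

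\subsection{Grafting trees and flows}

\begin{Definition}
\label{def:flow}
Let $\beta=(a_1,\dots,a_n)$. A \emph{slot} of $\beta$ is a pair $(i,h)$ with $a_i<h\le a_i+m$. Its \emph{children} are the indices $j>i$ such that $a_j=h$ and $a_k\ge h$ for $i<k<j$. A \emph{flow} on $\beta$ consists of integers $d_{i,h},c_{i,h}\ge0$, indexed by the slots, such that
\begin{equation}
\label{eq:flow}
d_{i,h}+c_{i,h}=d_{i,h+1}+\sum_{j\text{ child of }(i,h)}(1+d_{j,h+1}),
\end{equation}
with the convention $d_{i,a_i+m+1}=0$.
\end{Definition}

\begin{Proposition}[from \cite{Pons}]
\label{prop:flow}
The intervals $I$ with upper path $\beta$ are in bijection with the flows on $\beta$. The parts of $\mathbf C^*(I)$ are the non-zero $c_{i,h}$, and
\[
\dist(I)=\sum_{(i,h)}d_{i,h},\qquad c_0(I)=\sum_{j:\,a_j=0}(1+d_{j,1}).
\]
\end{Proposition}

In the example, the three flows on $02$ have $(d_{1,1},d_{1,2})=(0,0)$, $(0,1)$ and $(1,1)$. They correspond to the lower paths $02$, $01$ and $00$.

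\begin{proof}
We translate \cite[Propositions 4.11, 4.12, 4.15, 4.16, 5.11 and 5.14]{Pons}. Replace each vertical step of $\beta$ by a block of $m$ up-steps and each horizontal step by a down-step. The up-steps of the resulting Dyck path form a forest under nesting. The descendants of a vertex form its right subtree in the associated binary tree.

The cited results say that intervals with upper path $\beta$ correspond to the labellings $\ell$ of this forest by nonnegative integers such that $\ell(v)\ge1$ when $v$ is not last in its block, and
\[
d(v):=\sum_{v'\text{ strict descendant of }v}(1-\ell(v'))\;-\;\ell(v)\;\ge0
\]
for all $v$. The distance is $\sum_v d(v)$ and $c_0=\sum_v(1-\ell(v))$. The other $m$-contacts are $\ell(v)$ when $v$ is last in its block, and $\ell(v)-1$ otherwise.

The definition of $d$ is equivalent to $d(v)+\ell(v)=\sum(1+d(v'))$, summed over the children $v'$ of $v$. Likewise, $c_0$ is the sum of $1+d(v')$ over the roots. Now identify the slot $(i,h)$ with the up-step of the $i$-th block which ends at height $h$. Its children in the forest are $(i,h+1)$, if this is a slot, and the $(j,h+1)$ for $j$ a child of $(i,h)$. This gives \eqref{eq:flow}.
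\end{proof}

\subsection{Labelled paths}

We work with an alphabet $X=x_1+\dots+x_N$, where $N$ is arbitrarily large, and we set $L=mN$. It is convenient to store an area and a label in a single integer.

\begin{Definition}
A \emph{letter} is an integer $p$. Writing $p=Na+N-b$ with $1\le b\le N$, we call $a$ its \emph{level} and $b$ its \emph{label}. For a word $w=w_1\cdots w_n$, we write $x^w$ for the product of the $x_b$ over the labels of its letters, and
\[
\dinv(w)=\sum_{i<j}\kappa(w_i-w_j),\qquad \kappa(p)=\#\{0\le k<m:\ 0<p+kN<L\}.
\]
A \emph{ballot word} is a word of nonnegative letters with $w_1<N$ and $w_{i+1}<w_i+L$. Its levels form an area vector, called its \emph{shape}. We set
\[
G_\beta[X;q]=\sum_{w\text{ of shape }\beta}q^{\dinv(w)}x^w .
\]
\end{Definition}

A ballot word is thus a path whose labels increase strictly along each vertical run. In terms of levels and labels, $\dinv$ counts the triples $(i,j,k)$ with $i<j$ and $0\le k<m$ such that $a_i-a_j+k$ lies in $[1,m-1]$, or is $0$ with $b_i<b_j$, or is $m$ with $b_i>b_j$. This is the usual statistic, and $G_\beta$ is the symmetric function attached to $\beta$ in \cite{HHLRU}. By standardization, it equals the sum of $q^{\dinv(f)}Q_{\mathrm{co}(f)}$ over the parking functions $f$ of shape $\beta$ which appears in \cite{BPR}. For $I=[\alpha,\beta]$, we have $G_\beta[X;1]=e_{\mathbf R(I)}[X]$.

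In the example,
\[
G_{00}=q\,s_2+q^2s_{11},\qquad G_{01}=s_2+q\,s_{11},\qquad G_{02}=s_{11}.
\]

\section{Derived coinvariants}
\label{sec:derived}

\subsection{Definition}

Let $r$ be the number of sets of variables. Let $A$ be the ring of polynomial functions on $\CC^r$, and $A_+$ the ideal of the origin. Let $S=A^{\otimes n}$ be the ring of polynomial functions of $n$ points $P_1,\dots,P_n\in\CC^r$. For $f\in A$, we put $\tr(f)=\sum_if(P_i)$.

By a theorem of Weyl, the $\tr(f)$ with $f\in A_+$ generate the same ideal $\mathfrak I$ of $S$ as all the $\Sn$-invariants without constant term. Let $J$ be the ideal generated by the alternating polynomials, that is, by the determinants $\det(f_j(P_i))$. The space of \emph{higher coinvariants} is
\[
R_{n,r}=\sgn^{m-1}\otimes\; J^{m-1}/\,\mathfrak IJ^{m-1}.
\]
For $m=1$, this is the diagonal coinvariant ring. For $r=3$, it is isomorphic to the space of higher harmonics of \cite{BPR}.

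Let $\eta_1,\dots,\eta_n$ be the standard basis of $\CC^n$, and let $\mathfrak h\subset\CC^n$ be the hyperplane of vectors with sum zero. Each $f\in A$ gives two polynomial maps on $(\CC^r)^n$,
\[
\hat f=\sum_if(P_i)\,\eta_i\qquad\text{and}\qquad\tilde f=\hat f-\frac{\tr(f)}{n}\,\hat 1,
\]
with values in $\CC^n$ and in $\mathfrak h$ respectively. Let $U\subset(\CC^r)^n$ be the union of the $n$ subspaces $\{P_i=0\}$.

\begin{Definition}
For $0\le k\le n-1$, let $\cK_k$ be the space of maps $U\to\Lambda^k\mathfrak h$ spanned by the restrictions of the
\[
g\,\tilde f_1\wedge\dots\wedge\tilde f_k,\qquad g\in J^{m-1},\quad f_1,\dots,f_k\in A_+ .
\]
The natural action of $\Sn$ on $\cK_k$ is twisted by $\sgn^{m-1}$. The differential is
\[
\partial\bigl(g\,\tilde f_1\wedge\dots\wedge\tilde f_k\bigr)=\sum_{j}(-1)^{j-1}\tr(f_j)\,g\;\tilde f_1\wedge\dots\wedge\tilde f_{j-1}\wedge\tilde f_{j+1}\wedge\dots\wedge\tilde f_k .
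\]
The \emph{derived coinvariants} are the homology groups $H_i(\cK)$.
\end{Definition}

On the subspace $\{P_i=0\}$, the operator $\partial$ is the contraction with $-n$ times the $i$-th coordinate of $\mathfrak h$. Hence it is well defined and $\partial^2=0$. It commutes with $GL_r\times\Sn$.

\begin{Proposition}
\label{prop:H0}
All the $H_i(\cK)$ are finite dimensional, and $H_0(\cK)=R_{n,r}$.
\end{Proposition}

\begin{proof}
For $f\in A_+$, we have $\partial(\tilde f\wedge\omega)+\tilde f\wedge\partial\omega=\tr(f)\,\omega$. So $H_i(\cK)$ is a finitely generated module over the finite dimensional ring $S/\mathfrak I$.

For the second statement, we must show that any $g\in J^{m-1}$ which vanishes on $U$ belongs to $\mathfrak IJ^{m-1}$. For $a\in\CC^r$, expand
\[
g(P_1-a,\dots,P_n-a)=g+\sum_f g_f\,f(a),
\]
where $f$ runs over the non-constant monomials. As $J$ is stable under translations, each $g_f$ lies in $J^{m-1}$. The left side vanishes at $a=P_i$. Summing over $i$ gives $ng=-\sum_fg_f\tr(f)$.
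\end{proof}

\begin{Remark}
For $r=2$, the complex is due to Haiman \cite{Hai98,Hai02}. Up to the Koszul factor which removes translations, it is the complex of global sections of his resolution of the punctual Hilbert scheme, tensored by the Procesi bundle and by $\cO(m-1)$. His vanishing theorem then gives $H_i(\cK)=0$ for $i>0$. We do not use this exactness.
\end{Remark}

\subsection{Statement of the main result}

We write $\Frob$ for the Frobenius characteristic in the alphabet $X$, graded by one parameter $q_j$ for each set of variables, and
\[
\Phi_{n,r}(X;q_1,\dots,q_r)=\sum_i(-1)^i\Frob H_i(\cK)=\sum_k(-1)^k\Frob\cK_k .
\]
By Proposition~\ref{prop:H0} and the action of $GL_r$, this is a symmetric polynomial in $q_1,\dots,q_r$.

\begin{Theorem}[the derived trivariate formula]
\label{thm:main}
Let $r=3$. For all $m,n\ge1$,
\begin{equation}
\label{eq:main}
\Phi_{n,3}(X;q,t,1)=\sum_{I=[\alpha,\beta]}t^{\dist(I)}\,G_\beta[X;q],
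\end{equation}
summed over the intervals of $\Tam$. In particular,
\begin{align*}
\sum_i(-1)^i\dim H_i(\cK)&=(m+1)^n(mn+1)^{n-2},\\
\sum_i(-1)^i\dim H_i(\cK)^{\sgn}&=\frac{m+1}{n(mn+1)}\binom{(m+1)^2n+m}{n-1}.
\end{align*}
\end{Theorem}

Conjecture 1 of \cite{BPR} is \eqref{eq:main} with $\Frob H_0(\cK)$ alone on the left. So for given $m$ and $n$, that conjecture holds exactly when the contributions of the higher homology groups cancel at $q_3=1$.

When $n=2$, the map $\partial$ is injective, so there is no higher homology. In our example, the value of $\Frob R_{2,3}$ given in \cite{BPR} yields
\[
\Phi_{2,3}(X;q,t,u)=h_1(q,t,u)\,s_2+h_2(q,t,u)\,s_{11}.
\]
At $u=1$, this is indeed $G_{00}+(1+t)G_{01}+(1+t+t^2)G_{02}$.

\section{Removing a set of variables}
\label{sec:reduction}

In this section, we build a polynomial in $q_1,\dots,q_r$ and one more variable $\theta$. At $\theta=1$ it is $\pm\Phi_{n,r}$, and at $\theta=q_r$ it involves only $r-1$ sets of variables. We then compare the two values at $\theta=q_r=1$.

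\subsection{Three modules}

\begin{Definition}
Let $\cE_n$ be the $S$-subalgebra of $S\otimes\Lambda(\CC^n)$ generated by the $\hat f$ for $f\in A$. We define the following modules.
\begin{itemize}
\item $\cD_n=J^{m-1}\cE_n$.
\item $\cU_n$ is the space of restrictions to $U$ of the elements of $\cD_n$.
\item $\cM_n$ is the span of the $n$-tuples $(h(P_1)\omega,\dots,h(P_n)\omega)$, for $h\in A$ and $\omega\in\cD_n$.
\end{itemize}
If $\mathcal V$ is one of them and $\mathcal V^k$ is its part of exterior degree $k$, we set
\[
\ch\mathcal V=\sum_{k=0}^n(-\theta)^{n-k}\Frob(\sgn^{m-1}\otimes\mathcal V^k).
\]
Finally, $\sD_r=1+\sum_{n\ge1}\ch\cD_n$ and $\sU_r=\sum_{n\ge1}\ch\cU_n$.
\end{Definition}

For example, $\cE_n^n=J\,\eta_1\wedge\dots\wedge\eta_n$. So at $\theta=0$, the series $\ch\cD_n$ is the characteristic of $\sgn^m\otimes J^m$.

\begin{Lemma}
\label{lem:basic}
For $n\ge1$, the series $\ch\cD_n$ is divisible by $1-\theta$, and
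\begin{align}
\label{eq:U-K}
\ch\cU_n&=(1-\theta)\sum_k(-\theta)^{n-1-k}\Frob\cK_k,\\
\label{eq:U-M}
\ch\cU_n&=(1-q_1)\cdots(1-q_r)\,\ch\cM_n.
\end{align}
\end{Lemma}

\begin{proof}
The algebra $\cE_n$ is generated by $\hat1$ and the $\tilde f$ for $f\in A_+$. Therefore $\cD_n=\cD'\oplus(\hat1\wedge\cD')$, where $\cD'$ is the part with values in $\Lambda\mathfrak h$. This gives the divisibility. The restriction of $\cD'$ to $U$ is $\cK$, up to the twist, which gives \eqref{eq:U-K}.

Consider $\cD_n\otimes A$ as a space of functions of $(P_1,\dots,P_n,a)$. Then $\cM_n$ is its restriction to the union of the subspaces $\{a=P_i\}$. The change of variables $P_i\mapsto P_i-a$ sends this union to $U\times\CC^r$. It preserves $\cD_n\otimes A$, because $\cD_n$ is stable under translations. Hence $\cM_n\simeq\cU_n\otimes A$ as graded $\Sn$-modules, which is \eqref{eq:U-M}.
\end{proof}

\subsection{Ordered set partitions}

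The series $\sU_r$ and $\sD_r$ have poles at $q_j=1$. The key point is that their quotient has none.

\begin{Proposition}
\label{prop:polynomial}
The component of degree $n$ in $X$ of $\sU_r/\sD_r$ is a polynomial in $q_1,\dots,q_r$ and $\theta$.
\end{Proposition}

\begin{proof}
For $B\subset\{1,\dots,n\}$, we define $\cE_B$, $J_B$ and $\cD_B$ as before, using only the $P_i$ and $\eta_i$ with $i\in B$. All three are $\CC$ if $B$ is empty. If $B=B'\sqcup B''$, then $\cE_B\subset\cE_{B'}\cE_{B''}$. In top exterior degree this reads $J_B\subset J_{B'}J_{B''}$, and so $\cD_B\subset\cD_{B'}\cD_{B''}$.

Let $\pi=(B_0,\dots,B_j)$ be an ordered partition of $\{1,\dots,n\}$ into non-empty blocks. Let $\cU_\pi$ be the restriction of the $S$-module $\cD_{B_0}\cdots\cD_{B_j}$ to $\bigcup_{i\in B_0}\{P_i=0\}$. Thus
\[
\cU_\pi\simeq\cU_{B_0}\otimes\cD_{B_1}\otimes\dots\otimes\cD_{B_j}.
\]
If $\pi'$ is obtained by cutting a block $B_i$ into two consecutive blocks, then inclusion followed by restriction gives a map $\cU_\pi\to\cU_{\pi'}$. We give this map the sign $(-1)^i$. Two successive cuts can be made in exactly two orders, with opposite signs. So the sum of these maps is a differential on $\mathcal C=\bigoplus_\pi\cU_\pi$, where $\cU_\pi$ sits in degree $j$.

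This is a complex of finitely generated $S$-modules, compatible with $\Sn$ and with all the gradings. Its Euler characteristic is the component of degree $n$ of
\[
\sum_j(-1)^j\,\sU_r\,(\sD_r-1)^j=\sU_r/\sD_r .
\]
It suffices to show that $\mathcal C$ becomes exact after localization at any point of $(\CC^r)^n$ other than the origin, since its homology is then finite dimensional. Fix such a point. Let $O$ be the set of indices $i$ for which $P_i=0$ there, and let $O'\neq\emptyset$ be its complement. From now on, all modules are extended to the local ring of this point.

\smallskip
\emph{Claim 1. For every $B$, we have $\cD_B=\cD_{B\cap O}\,\cD_{B\cap O'}$.}

We view $\cE_B^1$ as a set of vectors indexed by $B$. It is an algebra for the entrywise product. Choose a linear form $\lambda$ on $\CC^r$ such that $\lambda(P_j)\neq0$ at our point for all $j\in O'$. The vector $e$ with entries
\[
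e_i=\prod_{j\in B\cap O'}\bigl(\lambda(P_i)-\lambda(P_j)\bigr)
\]
belongs to $\cE^1_B$. Its entries are zero on $O'$ and invertible on $O$. So $\cE_B^1$ contains $\prod_{i\in B\cap O}(1-e/e_i)$, which is the indicator vector of $B\cap O'$. It follows that $\cE^1_B=\cE^1_{B\cap O}\oplus\cE^1_{B\cap O'}$. Taking exterior products gives the factorization of $\cE_B$, then that of $J_B$, and the claim follows.

\smallskip
As a consequence, if $B_0$ meets $O$, then $\cU_\pi$ depends only on the two ordered partitions that $\pi$ induces on $O$ and on $O'$. If $B_0$ does not meet $O$, then $\cU_\pi=0$ and we discard $\pi$.

\smallskip
\emph{Claim 2. The localized complex is exact.}

Call a block \emph{mixed} if it meets both $O$ and $O'$. Let $B$ be the first block of $\pi$ which meets $O'$. If $B$ is not mixed, then $B\ne B_0$ and the block before $B$ is contained in $O$. So the partitions are matched in pairs
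\[
(\dots,B,\dots)\longrightarrow(\dots,B\cap O,\,B\cap O',\dots)\qquad\text{with $B$ mixed},
\]
and the map inside each pair is an isomorphism.

We attach to $\pi$ the triple $(n_1,-n_2,-n_3)$, where
\begin{itemize}
\item $n_1$ is the total number of blocks of the two induced partitions;
\item $n_2$ is the number of blocks meeting $O$, up to and including $B$;
\item $n_3$ is the number of mixed blocks after $B$.
\end{itemize}
A cut increases $n_1$ unless it separates a mixed block into its parts in $O$ and $O'$, in which case $n_1$ is unchanged. Separating a mixed block after $B$ keeps $n_2$ and decreases $n_3$. Replacing $B$ by $(B\cap O',B\cap O)$ decreases $n_2$. The only other cut is the one inside a pair, and it preserves the triple. So the lexicographic order on triples filters the complex, and the associated graded complex is a direct sum of isomorphisms.
\end{proof}

\subsection{The two specializations}

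\begin{Proposition}
\label{prop:cancel}
For $r\ge1$, we have
\[
\sD_r\big|_{\theta=q_r}=\sD_{r-1}\big|_{\theta=0},\qquad
\sU_r\big|_{\theta=q_r}=(1-q_r)\,\sU_{r-1}\big|_{\theta=0}.
\]
\end{Proposition}

\begin{proof}
Let $z$ be the last coordinate of $\CC^r$. We write $z_i=z(P_i)$ and $f'=\partial f/\partial z$. Let $\iota_i$ be the contraction with the $i$-th coordinate of $\CC^n$. Consider the operators
\[
\delta=\hat z\wedge(\cdot),\qquad\delta^*=\sum_i\iota_i\frac{\partial}{\partial z_i}
\]
on $S\otimes\Lambda(\CC^n)$. We have $\delta^2=0$. On elements of exterior degree $k$ and of degree $l$ in the $z_i$, the operator $\delta\delta^*+\delta^*\delta$ is the multiplication by $e=l+n-k$. Both $\delta$ and $\delta^*$ preserve $e$.

Clearly $\delta$ preserves $\cD_n$. Let us check that $\delta^*$ does too. Take $g\in J^{m-1}$ and $\omega=\hat f_1\wedge\dots\wedge\hat f_k$. Write $\omega_j$ and $\omega_{jj'}$ for the products with the indicated factors omitted. Then
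\[
\delta^*(g\omega)=\sum_j\pm\Bigl(\sum_if_j(P_i)\frac{\partial g}{\partial z_i}+g\tr(f_j')\Bigr)\omega_j+\sum_{j\ne j'}\pm\, g\,\widehat{f_jf'_{j'}}\wedge\omega_{jj'} .
\]
The derivation $\sum_if_j(P_i)\,\partial/\partial z_i$ commutes with $\Sn$. So it preserves the alternating polynomials, and hence $J^{m-1}$. Thus $\delta^*(g\omega)\in\cD_n$.

Acting on each entry, the two operators also preserve $\cM_n$. For $\delta^*$, this follows from
\[
\delta^*\bigl(h(P_i)\,g\omega\bigr)=h(P_i)\,\delta^*(g\omega)+\sum_j(-1)^{j-1}(h'f_j)(P_i)\,g\omega_j .
\]

In $\cD_n$ and in $\cM_n$, the subcomplex for $\delta$ with a given value $e>0$ is therefore exact. At $\theta=q_r$, its elements are counted with the weight $(-1)^{n-k}q_r^e$, so it contributes $0$. What remains is the part with $k=n$ and $l=0$. This is the part of top exterior degree of the same module for $r-1$ sets of variables. We conclude with \eqref{eq:U-M}.
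\end{proof}

\begin{Theorem}
\label{thm:reduction}
For every $r\ge1$,
\[
\sum_{n\ge1}(-1)^{n-1}\,\Phi_{n,r}(X;q_1,\dots,q_{r-1},1)=\frac{\sU_{r-1}}{\sD_{r-1}}\bigg|_{\theta=0}.
\]
\end{Theorem}

As an example, take $r=1$. With no variables at all, $J=0$ for $n\ge2$, so the right side is $s_1/(1+s_1)$. We get $\Phi_{n,1}(X;1)=s_1^n$, the regular representation, as expected for the classical coinvariants.

\begin{proof}
Let $Q=\sU_r/((1-\theta)\sD_r)$. By Lemma~\ref{lem:basic}, we have $\sU_r=0$ and $\sD_r=1$ at $\theta=1$. With Proposition~\ref{prop:polynomial}, this shows that each component of $Q$ is a polynomial in $q_1,\dots,q_r,\theta$. By \eqref{eq:U-K} and Proposition~\ref{prop:cancel},
\[
Q\big|_{\theta=1}=\sum_{n\ge1}(-1)^{n-1}\Phi_{n,r},\qquad Q\big|_{\theta=q_r}=\frac{\sU_{r-1}}{\sD_{r-1}}\bigg|_{\theta=0}.
\]
These are identities between polynomials in each degree, so we may set $q_r=1$ in both.
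\end{proof}

\subsection{Back to the plane}

We use plethystic notation and the modified Macdonald polynomials $\Ht_\mu$. Let $a,l,a',l'$ denote the arm, leg, coarm and coleg of a cell of $\mu$. We set $M=(1-q)(1-t)$ and
\[
B_\mu=\sum q^{a'}t^{l'},\qquad T_\mu=\prod q^{a'}t^{l'},\qquad W_\mu=\prod(q^a-t^{l+1})(t^l-q^{a+1}).
\]

\begin{Theorem}[from \cite{Hai02}, Sections 2 and 3]
\label{thm:haiman}
Let $r=2$. Let $\mathcal P$ and $\cB$ be the Procesi bundle and the tautological bundle on $\Hilb^n(\CC^2)$. For all $k\ge0$, the bundle $\mathcal P\otimes\cB^{\otimes k}$ has no higher cohomology. Its space of sections is the polygraph ring, that is, the $S$-submodule of $S\otimes(\CC^n)^{\otimes k}$ generated by the $\hat f_1\otimes\dots\otimes\hat f_k$.

If $\mathcal V$ is an equivariant direct summand of $\cB^{\otimes k}$, with character $V_\mu$ at the fixed point $\mu$, then
\[
\Frob H^0(\mathcal P\otimes\mathcal V)=\sum_{\mu\vdash n}V_\mu T_\mu\Ht_\mu[X]/W_\mu .
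\]
\end{Theorem}

\begin{Corollary}
\label{cor:algebra}
We have
\[
\sum_{n\ge1}(-1)^{n-1}\Phi_{n,3}(X;q,t,1)=M\,\frac{\sum_\mu B_\mu T_\mu^{m+1}\Ht_\mu[X]/W_\mu}{\sum_\mu T_\mu^{m+1}\Ht_\mu[X]/W_\mu},
\]
where $\mu$ runs over all partitions, including the empty one.
\end{Corollary}

\begin{proof}
Take $k=mn$ and $k=mn+1$ in Theorem~\ref{thm:haiman}, and antisymmetrize $m$ groups of $n$ tensor factors. On bundles, we obtain $(\Lambda^n\cB)^{\otimes m}$ and $(\Lambda^n\cB)^{\otimes m}\otimes\cB$, with characters $T_\mu^m$ and $T_\mu^mB_\mu$. On sections, we obtain $\sgn^{m-1}\otimes\cD_n^n$ and $\sgn^{m-1}\otimes\cM_n^n$. By \eqref{eq:U-M}, the right side is thus $\sU_2/\sD_2$ at $\theta=0$. We apply Theorem~\ref{thm:reduction}.
\end{proof}

\section{The generating function of intervals}
\label{sec:series}

\subsection{Statement of the enumerative result}

It remains to see that the quotient of Corollary~\ref{cor:algebra} enumerates intervals. Our proof keeps track of the contacts at no extra cost, so we record them in a second alphabet $Y$. Let
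\[
\Psi_n[X,Y]=\sum_{I=[\alpha,\beta]}t^{\dist(I)}\,G_\beta[X;q]\;e_{\mathbf C(I)}[Y],
\]
summed over the intervals of $\Tam$. With $\nabla\Ht_\mu[X]=T_\mu\Ht_\mu[X]$, let
\[
\Omega[X,Y]=\sum_{n\ge0}\nabla^me_n\Bigl[\frac{XY}{M}\Bigr]=\sum_\mu\frac{T_\mu^m\,\Ht_\mu[X]\,\Ht_\mu[Y]}{W_\mu}.
\]
The second equality is the Macdonald Cauchy identity. We write $\Omega^\bullet[X,Y]$ for the last sum with an extra factor $B_\mu$ in each term.

\begin{Theorem}
\label{thm:series}
We have
\[
\sum_{n\ge1}(-1)^{n-1}\Psi_n[X,Y]=M\,\frac{\Omega^\bullet[X,Y]}{\Omega[X,Y]} .
\]
\end{Theorem}

We need two known results on Macdonald polynomials. The first one is the eigenvalue equation of the Macdonald operator \cite{GHT}:
\begin{equation}
\label{eq:D0}
\sum_{c\ge0}(-1)^ce_c[Y]\cdot[v^c]\,\Ht_\mu[Y+Mv]=(1-MB_\mu)\,\Ht_\mu[Y].
\end{equation}
The second one is the monomial expansion of $\Omega$. We write $(q)_j=(1-q)\cdots(1-q^j)$.

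\begin{Theorem}[from \cite{CM25}, Theorem A]
\label{thm:CM}
The series $\Omega[X,Y]$ is a sum over all finite multisets of triples $(a,b,c)$ with $a\ge0$ and $b,c\ge1$. List the triples by decreasing $a$, breaking ties by increasing $b$ and then by increasing $c$. If $j_1,j_2,\dots$ are the multiplicities, the multiset contributes
\[
\frac{\prod_it^{a_i}x_{b_i}y_{c_i}}{(q)_{j_1}(q)_{j_2}\cdots}\;\prod_{i<j}q^{\max\left(0,\;m-1-a_i+a_j+\mathbf 1_{b_i>b_j}+\mathbf 1_{c_i>c_j}\right)} .
\]
\end{Theorem}

\subsection{An algebra of letters}

The function $\kappa$ satisfies
\begin{equation}
\label{eq:kappa}
\kappa(p+N)=\kappa(-p)\quad\text{for all }p,\qquad\kappa(p)-\kappa(-p)=\mathbf 1_{p<L}\quad\text{for }p>0 .
\end{equation}
The first identity comes from the substitution $k\mapsto m-1-k$. The second follows from it, since $\kappa(p)-\kappa(p+N)$ telescopes.

\begin{Definition}
We consider variables $\zeta_p$, for $p\in\mathbb Z$, subject to
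\[
\zeta_p\zeta_{p'}=q\,\zeta_{p'}\zeta_p\quad\text{if }0<p-p'<L,\qquad\zeta_p\zeta_{p'}=\zeta_{p'}\zeta_p\quad\text{if }p-p'\ge L.
\]
The scalars are $\mathbb Q(q)[t,v,s,s_1,s_2,\dots]$. We allow infinite sums of distinct ordered monomials, provided that the indices are bounded below. For a word $w$ with levels $a_i$, we write $\zeta_w=\zeta_{w_1}\cdots\zeta_{w_n}$ and
\[
\ev(\zeta_w)=q^{\dinv(w)}\,x^w\prod_it^{\max(a_i,0)} .
\]
\end{Definition}

By the second identity of \eqref{eq:kappa}, $\ev$ respects the relations. It extends to a linear map with values in power series in $t$ and the $x_b$. Let $\sigma$ be the automorphism $\zeta_p\mapsto\zeta_{p+N}$. The first identity of \eqref{eq:kappa} gives a \emph{rotation rule}: if $w$ has $k$ nonnegative letters, then for any element $\xi$,
\begin{equation}
\label{eq:rotate}
\ev\bigl(\sigma(\zeta_w)\,\xi\bigr)=t^k\ev(\xi\,\zeta_w).
\end{equation}

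Let $\varphi(x)=\sum_j(-1)^jq^{\binom j2}x^j/(q)_j$. This series satisfies $\varphi(qx)-\varphi(x)=x\varphi(qx)$ and $\varphi(x)^{-1}=\sum_jx^j/(q)_j$. Our main tool is the ordered product
\[
E(s)=\cdots\varphi(s\zeta_2)\,\varphi(s\zeta_1)\,\varphi(s\zeta_0).
\]

\begin{Lemma}
\label{lem:ev}
For all integers $k_1,\dots,k_g$,
\[
\ev\bigl(E(s_1)^{k_1}\cdots E(s_g)^{k_g}\bigr)=\Omega[X,\,-k_1s_1-\dots-k_gs_g].
\]
\end{Lemma}

\begin{proof}
We first expand $E(s_g)^{-1}\cdots E(s_1)^{-1}$. A term is a multiset of pairs $(p,c)$, where $\zeta_p$ is taken from $E(s_c)^{-1}$, and it has the same denominator as in Theorem~\ref{thm:CM}. The order used in that theorem is by decreasing letter, then by increasing $c$.

Consider two pairs $(p,c)$ and $(p',c')$ with $p>p'$, with levels $a,a'$ and labels $b,b'$. A direct count gives
\begin{align*}
\kappa(p-p')&=\max(0,\;m-a+a'+\mathbf 1_{b>b'}),\\
\kappa(p'-p)&=\max(0,\;m-1-a+a'+\mathbf 1_{b>b'}).
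\end{align*}
As $\zeta_p$ stands to the left of $\zeta_{p'}$ exactly when $c>c'$, their contribution to $\dinv$ is the exponent in Theorem~\ref{thm:CM}. The same holds for $p=p'$, because $\kappa(0)=m-1$.

Since $\Omega$ is symmetric in $Y$, this proves the lemma when all the $k_i$ are $-1$. By repeating variables, it holds for all $k_i\le0$. In each degree in $X$, both sides are polynomials in the $k_i$, because $E^k=\sum_j\binom kj(E-1)^j$. So they agree for all integers.
\end{proof}

\subsection{The exchange relation}

For an integer $\rho$, let $\Gamma(\rho,d)$ be the sum of the $\zeta_w$ over the words $w$ made of $d$ nonnegative letters with $w_1<\rho$ and $w_{i+1}<w_i+L$. In particular $\Gamma(\rho,0)=1$, and $\Gamma(N,d)$ is the sum of the ballot words of length $d$. For a set of integers $\Theta$, we write $E_\Theta$ for the series obtained from $E=E(s)$ by replacing $\zeta_p$ with $q\zeta_p$ for all $p\in\Theta$. Only the nonnegative elements of $\Theta$ matter.

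\begin{Proposition}
\label{prop:exchange}
For every $\rho$, we have
\begin{equation}
\label{eq:grow}
E_{(-\infty,\rho)}=\sum_{c\ge0}s^c\,\Gamma(\rho,c)\,E .
\end{equation}
For every letter $p<0$ and every $d\ge0$, we have
\begin{equation}
\label{eq:exchange}
E\;\zeta_p\,\Gamma(p+L,d)=\sum_{c\ge0}s^c\,\zeta_p\,\Gamma(p+L,d+c)\;E .
\end{equation}
\end{Proposition}

In other words, moving $E$ to the right across a negative letter and the word which follows it lengthens that word. This is how the inequalities $c_{i,h}\ge0$ of a flow will appear.

\begin{proof}
Let $j\ge0$. In $E_{\{j\}}-E$, the factor $\varphi(s\zeta_j)$ is replaced by $s\zeta_j\varphi(qs\zeta_j)$. Moving this $\zeta_j$ to the far left or to the far right gives
\[
E_{\{j\}}-E=s\,\zeta_j\,E_{[j,j+L)}=s\,E_{(j-L,j]}\,\zeta_j .
\]
Now take an open interval $(\lambda,\rho)$ and add its elements one at a time, first in increasing order and then in decreasing order. We get
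\begin{equation}
\label{eq:twoways}
E_{(\lambda,\rho)}-E=s\sum_j\zeta_j\,E_{(\lambda,\,j+L)}=s\sum_jE_{(j-L,\,\rho)}\,\zeta_j,
\end{equation}
where both sums run over the $j\ge0$ with $\lambda<j<\rho$. Iterating the first equality with $\lambda=-\infty$ proves \eqref{eq:grow}.

For \eqref{eq:exchange}, put $\rho=p+L$, so that $\rho<L$. The commutation relations give $E\zeta_p=\zeta_pE_{(-\infty,\rho)}$. So we must show that
\[
E_{(-\infty,\rho)}\,\Gamma(\rho,d)=\sum_cs^c\,\Gamma(\rho,d+c)\,E .
\]
For $d=0$, this is \eqref{eq:grow}. For $d\ge1$ and $0\le i\le d$, define
\[
\Sigma_i=\sum_w\zeta_{w_1}\cdots\zeta_{w_i}\;E_{(w_{i+1}-L,\;w_i+L)}\;\zeta_{w_{i+1}}\cdots\zeta_{w_d},
\]
summed over the words of $\Gamma(\rho,d)$, with the conventions $w_0=p$ and $w_{d+1}=0$. Let $1\le i\le d$, and fix all the letters but $w_i$. Then $w_i$ runs over the nonnegative elements of $(w_{i+1}-L,\,w_{i-1}+L)$. So the second equality of \eqref{eq:twoways} gives $\Sigma_i=\Sigma_{i-1}$.

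Since $w_1-L<0$, we have $\Sigma_0=E_{(-\infty,\rho)}\Gamma(\rho,d)$. At the other end, $\Sigma_d=\sum_w\zeta_wE_{(-\infty,\,w_d+L)}$, which is $\sum_cs^c\,\Gamma(\rho,d+c)E$ by \eqref{eq:grow}.
\end{proof}

\subsection{Building an interval level by level}

Let $Z=s_1+\dots+s_g$ and $\bE=E(s_1)\cdots E(s_g)$.

\begin{Definition}
For $h\ge1$, an \emph{$h$-frame} $(u;d)$ is a ballot word $u$ whose levels are less than $h$, together with an integer $d_i\ge0$ for each letter $u_i$. Its \emph{fillings} are the ballot words obtained by inserting $d_i$ letters of level at least $h$ right after $u_i$, for every $i$. A \emph{$0$-frame} is an integer $c\ge0$, and its fillings are all the ballot words of length $c$.

For an $h$-frame $F$, we set
\[
\langle F\rangle=\sum_{w\text{ filling of }F}\sigma^{-h}(\zeta_w),\qquad V(F)=\ev\bigl(\langle F\rangle\,\bE\bigr).
\]
\end{Definition}

An $(h+1)$-frame $(u';d')$ \emph{refines} an $h$-frame $(u;d)$ if $u$ is obtained from $u'$ by erasing the letters of level $h$, and if for each remaining letter $i$,
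\begin{equation}
\label{eq:refine}
d_i=d'_i+\sum_j(1+d'_j),
\end{equation}
where $j$ runs over the consecutive erased letters which follow $i$. A $1$-frame $(u';d')$ refines the $0$-frame $c$ if $c=\sum_j(1+d'_j)$.

Erasing all the letters above a given level in a ballot word leaves a ballot word. So the fillings of a frame are the disjoint union of the fillings of the frames which refine it.

\begin{Lemma}
\label{lem:step}
For every frame $F$,
\[
V(F)=\sum_{(u;d)\text{ refining }F}t^{\sum_id_i}\sum_{c}\;\prod_ih_{c_i}[Z]\;V(u;d+c),
\]
where $c$ runs over the vectors of nonnegative integers indexed by the letters of $u$.
\end{Lemma}

\begin{proof}
Let $F$ be an $h$-frame. We have $\langle F\rangle=\sum\sigma\langle u;d\rangle$, summed over the refining frames. By \eqref{eq:rotate},
\[
\ev\bigl(\sigma\langle u;d\rangle\,\bE\bigr)=t^{\sum d_i}\ev\bigl(\bE\,\langle u;d\rangle\bigr).
\]
Put $p_i=u_i-(h+1)N<0$. An inserted letter is larger than every letter of $u$, so it puts no condition on the next letter of $u$. Hence $\langle u;d\rangle$ is the product, from left to right, of the $\zeta_{p_i}\Gamma(p_i+L,d_i)$. We move each factor of $\bE$ across this product with \eqref{eq:exchange}. The $g$ successive lengthenings of the $i$-th word add up to $c_i$ with total weight $h_{c_i}[Z]$.
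\end{proof}

\begin{Proposition}
\label{prop:catalytic}
Summing over the intervals of all sizes, with weight $1$ for size $0$, we have
\[
\sum_{I=[\alpha,\beta]}v^{c_0(I)}\,t^{\dist(I)}\,G_\beta[X;q]\;h_{\mathbf C^*(I)}[Z]=\frac{\Omega[X,Mv-Z]}{\Omega[X,-Z]} .
\]
\end{Proposition}

\begin{proof}
We compute $\Xi=\sum_cv^c\,V(c)$, summed over the $0$-frames, in two ways.

\smallskip
\emph{Claim 1. $\Xi$ is the sum over intervals multiplied by $\Omega[X,-Z]$.}

We work modulo the terms of degree more than $n_0$ in $X$, so we can ignore the frames whose fillings are longer than $n_0$. Apply Lemma~\ref{lem:step} exactly $H=mn_0+1$ times. A term of the result is a sequence of $h$-frames $(u^h;d^h)$ and of vectors $c^h$, for $1\le h\le H$, such that $(u^{h+1};d^{h+1})$ refines $(u^h;d^h+c^h)$.

A ballot word of length at most $n_0$ has levels at most $m(n_0-1)$. So the term vanishes unless $d^H=c^H=0$. In this case, put $w=u^H$ and let $\beta=(a_i)$ be its shape. Each $u^h$ is the subword of $w$ formed by the letters of level less than $h$. We index the entries of $d^h$ and $c^h$ by positions in $w$, and call them $d_{i,h}$ and $c_{i,h}$, for $h>a_i$.

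When $h>a_i+m$, the sum in \eqref{eq:refine} is empty, so $d_{i,h}=c_{i,h}=0$ by descending induction on $h$. When $(i,h)$ is a slot, the refinement condition is exactly \eqref{eq:flow}. So the terms correspond to the pairs made of a ballot word $w$ and a flow on its shape. By Proposition~\ref{prop:flow}, such a term equals
\[
v^{c_0(I)}\,t^{\dist(I)}\,h_{\mathbf C^*(I)}[Z]\;\ev\bigl(\sigma^{-H}(\zeta_w)\,\bE\bigr).
\]
All the letters of $\sigma^{-H}(\zeta_w)$ are less than $-L$. They carry no power of $t$ and create no $\dinv$ with the letters of $\bE$. The last factor is therefore $q^{\dinv(w)}x^w\ev(\bE)$, and $\ev(\bE)=\Omega[X,-Z]$ by Lemma~\ref{lem:ev}.

\smallskip
\emph{Claim 2. $\Xi=\Omega[X,Mv-Z]$.}

Write $E(v)=\sigma(E(v))\,\Pi(v)$ with $\Pi(v)=\varphi(v\zeta_{N-1})\cdots\varphi(v\zeta_0)$. By \eqref{eq:grow},
\[
\sum_cv^c\,\Gamma(N,c)=\sigma(E(v))\,\Pi(qv)\,E(v)^{-1}=\sigma\bigl(E(v)E(qv)^{-1}\bigr)\,E(qv)\,E(v)^{-1}.
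\]
The rotation rule \eqref{eq:rotate} now gives
\[
\Xi=\ev\bigl(E(qv)\,E(v)^{-1}\,\bE\,E(tv)\,E(qtv)^{-1}\bigr).
\]
By Lemma~\ref{lem:ev}, this is $\Omega[X,(1-q-t+qt)v-Z]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
As $N$ and $g$ are arbitrary, Proposition~\ref{prop:catalytic} is an identity of symmetric functions. We substitute $Z=-Y$, so that $h_c[Z]=(-1)^ce_c[Y]$, and we clear the denominator. Then we replace each $v^c$ by $(-1)^ce_c[Y]$. Using \eqref{eq:D0} and the fact that $\mathbf C(I)$ is a partition of $n$, we obtain
\[
\Omega\cdot\Bigl(1+\sum_{n\ge1}(-1)^n\Psi_n\Bigr)=\Omega-M\Omega^\bullet.\qedhere
\]
\end{proof}

\subsection{The main result and the rise-contact symmetry}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply to Theorem~\ref{thm:series} the ring morphism which sends every $e_k[Y]$ to $1$. In degree $n$, this is the scalar product with $e_n$, so it sends $\Ht_\mu[Y]$ to $T_\mu$. The right side becomes the quotient of Corollary~\ref{cor:algebra}, and $\Psi_n$ becomes the right side of \eqref{eq:main}. This proves \eqref{eq:main}.

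At $q=t=1$, we get $\sum_Ie_{\mathbf R(I)}$. The representation with characteristic $e_{\mathbf R(I)}$ contains the sign once, and its dimension is the number of parking functions on the upper path of $I$. The two numerical formulas then follow from \eqref{eq:intervals} and \eqref{eq:labelled}.
\end{proof}

\begin{Corollary}
\label{cor:symmetry}
The polynomial $\Psi_n[X,Y]$ is unchanged when $X$ and $Y$ are exchanged. It is also unchanged when $q$ and $t$ are exchanged.
\end{Corollary}

\begin{proof}
Both symmetries hold for $\Omega$ and $\Omega^\bullet$. The first is visible on each term, and the second comes from conjugating $\mu$.
\end{proof}

In our example, $s_2[X]s_{11}[Y]$ and $s_{11}[X]s_2[Y]$ both have coefficient $1+q+t$ in $\Psi_2$. At $q=1$, we have $\Psi_n=\sum_It^{\dist(I)}e_{\mathbf R(I)}[X]\,e_{\mathbf C(I)}[Y]$. The first symmetry is then the rise-contact symmetry of \cite[Theorem 5.5]{Pons}, without its separate marking of $c_0$ and of the initial rise.

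\section{The Hilbert scheme of $\CC^3$}
\label{sec:hilb}

\subsection{Definition and statement of the geometric result}

We now fix $r=3$ and $n$, and we let $m$ vary. Let $\mathrm H_n$ be the smoothable component of $\Hilb^n(\CC^3)$, that is, the reduced closure of the locus of $n$ distinct points. Let $\cB$ be its tautological bundle, whose fibre at an ideal $\mathfrak a$ is $A/\mathfrak a$. We put $\cB'=\cB/\cO$ and $\cO(1)=\Lambda^n\cB$.

\begin{Definition}
Let $\mathrm F_n\subset\mathrm H_n$ be the fibre of the universal family over $0\in\CC^3$. It parametrizes the subschemes containing the origin. On $\mathrm F_n$, the formula $f\mapsto\tr(f)-nf(0)$ defines a map $\cB'\to\cO$, where $\tr$ is the trace of multiplication. Let $\mathrm Z_n$ be its zero scheme, and let $\cH_i$ be the homology sheaves of its Koszul complex $\Lambda^\bullet\cB'$. The \emph{virtual Hilbert polynomial} of $\mathrm Z_n$ is
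\[
\chi^{\mathrm{vir}}_n(m)=\sum_i(-1)^i\,\chi\bigl(\mathrm Z_n,\cH_i(m)\bigr).
\]
\end{Definition}

The scheme $\mathrm Z_n$ is projective, and its points are the smoothable subschemes supported at the origin. It is locally cut out by $n-1$ equations in a scheme of dimension $3n-3$, so its expected dimension is $2n-2$. For instance, $\mathrm Z_2=\mathbb P^2$ and $\chi^{\mathrm{vir}}_2(m)=\binom{m+2}{2}$, the number of intervals in a chain with $m+1$ elements. The three-dimensional torus acts on everything, which refines $\chi_n^{\mathrm{vir}}(m)$ to a Laurent polynomial $\chi_n^{\mathrm{vir}}(m;q,t,u)$.

\begin{Theorem}[geometric version]
\label{thm:geometric}
For all $m,n\ge1$, the number $\chi^{\mathrm{vir}}_n(m)$ is the number of intervals of $\Tam$. More precisely,
\[
\chi^{\mathrm{vir}}_n(m;q,t,1)=\sum_{I=[\alpha,\beta]}t^{\dist(I)}\,\langle G_\beta[X;q],e_n\rangle .
\]
\end{Theorem}

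\begin{proof}
Let $\mathsf A\subset S$ be the space of alternating polynomials, and $\mathsf A^m$ the span of the products of $m$ of them. On ordered $n$-tuples of distinct points, $\cB$ becomes the trivial bundle $\CC^n$ and its section $f\in A$ becomes $\hat f$. So the determinants $\det(f_j(P_i))$ are the Pl\"ucker coordinates of $\mathrm H_n$. They embed $\mathrm H_n$ as a closed subscheme of a projective space over $\operatorname{Spec}S^{\Sn}$, and the homogeneous coordinate ring is $\mathsf A^m$ in degree $m\geq1$, as in \cite{Hai98}. In particular, $H^0(\mathrm H_n,\cO(m))=\mathsf A^m$ for large $m$.

The universal family is finite, flat and generically \'etale over the integral scheme $\mathrm H_n$. Hence it is reduced, and configurations of distinct points are dense in it. Translations identify it with $\mathrm F_n\times\CC^3$, so $\mathrm F_n$ has the same two properties. A section of $\Lambda^k\cB'(m)$ on $\mathrm F_n$ is thus determined by its values on the $n$-tuples of distinct points of $U$.

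The maps $\tilde f$ are $\Sn$-equivariant. So, taking the twist into account, $\cK_k^{\sgn}$ is spanned by the $g\,\tilde f_1\wedge\dots\wedge\tilde f_k$ with $g\in\mathsf A^m$. By the previous paragraph, it is the image of
\[
\mathsf A^m\otimes\Lambda^kA_+\longrightarrow H^0\bigl(\mathrm F_n,\Lambda^k\cB'(m)\bigr),
\]
and $\partial$ is the Koszul differential. Finitely many elements of $\Lambda^kA_+$ generate $\Lambda^k\cB'|_{\mathrm F_n}$. By Serre's vanishing theorem, the map is therefore onto for large $m$. By the same theorem, for large $m$ we have
\begin{equation}
\label{eq:serre}
H_i(\cK)^{\sgn}=H^0\bigl(\mathrm Z_n,\cH_i(m)\bigr),
\end{equation}
and $\cH_i(m)$ has no higher cohomology. So Theorem~\ref{thm:main} gives the result for large $m$.

To reach all $m\ge1$, we use that both sides satisfy linear recurrences in $m$. Choose finitely many homogeneous sections which generate $\cO(1)$. Their Koszul complex is exact and locally split, so the left side satisfies a recurrence whose characteristic roots are monomials in $q$ and $t$. For the right side, send all the $e_k[X]$ and $e_k[Y]$ to $1$ in Theorem~\ref{thm:series}. This writes it as a fixed linear combination, over $\mathbb Q(q,t)$, of $m$-th powers of monomials. The difference of the two sides thus satisfies a recurrence with non-zero roots. As it vanishes for large $m$, it vanishes for all $m\ge1$.
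\end{proof}

\subsection{Small and large numbers of points}

For few points, Theorem~\ref{thm:geometric} has consequences in which nothing is virtual. We use two results on Hilbert schemes of threefolds. The punctual Hilbert scheme $\Hilb^n_0(\CC^3)$ is irreducible for $n\le11$, by Jelisiejew and Keneshlou \cite{JK}. The scheme $\Hilb^n(\CC^3)$ is normal and Gorenstein for $n\le7$, by Hu \cite{Hu}.

\begin{Corollary}
\label{cor:small}
\leavevmode
\begin{enumerate}
\item For $n\le11$, the variety $\Hilb^n_0(\CC^3)$ has degree $n^{n-3}(2n-2)!/(n-1)!$ in its Pl\"ucker embedding.
\item For $n\le7$ and $m$ large enough, the conjecture of Bergeron and Pr\'eville-Ratelle holds for the alternating part of $R_{n,3}$. In particular, this part has dimension \eqref{eq:intervals}.
\end{enumerate}
\end{Corollary}

For $n=2,3,4,5$, the degrees are $1$, $12$, $480$ and $42000$.

\begin{proof}
Let $n\le11$. By irreducibility, $\Hilb_0^n(\CC^3)$ is the closure of the curvilinear locus. So it has dimension $2n-2$ and it is the support of $\mathrm Z_n$. Near a curvilinear point, after a linear change of coordinates, $\mathrm H_n$ is the affine space of the ideals
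\[
\bigl(f(x),\;y-g(x),\;z-h(x)\bigr),
\]
with $f$ monic of degree $n$ and $g,h$ of degree less than $n$. The subscheme $\mathrm F_n$ is given by $f(0)=g(0)=h(0)=0$. The equations of $\mathrm Z_n$ are the first $n-1$ power sums of the roots of $f$, which generate the same ideal as the remaining coefficients of $f$. So near this point $\mathrm Z_n$ is smooth and $\cH_i=0$ for $i>0$.

It follows that the degree is $(2n-2)!$ times the coefficient of $m^{2n-2}$ in $\chi^{\mathrm{vir}}_n(m)$. By \eqref{eq:intervals}, this coefficient is $n^{n-3}/(n-1)!$.

For $n\le7$, the scheme $\mathrm H_n$ is Cohen--Macaulay, and hence so are the universal family and $\mathrm F_n$. As $\mathrm Z_n$ has the expected dimension, $\cH_i=0$ for $i>0$. By \eqref{eq:serre}, $\cK^{\sgn}$ has no higher homology for large $m$, and we apply Theorem~\ref{thm:main}.
\end{proof}

\begin{Remark}
\label{rem:ercan}
For many points, the higher homology cannot be left out of Theorem~\ref{thm:main}. Ercan \cite{Ercan} constructs a divisor of $\mathrm H_{96}$ made of subschemes supported at a single point. So $\mathrm Z_{96}$ has dimension $284$, whereas $2n-2=190$. By \eqref{eq:serre}, the dimension of $H_0(\cK)^{\sgn}$ then grows like $m^{284}$, faster than \eqref{eq:intervals}. Theorem~\ref{thm:main} says that the higher homology cancels this excess exactly.

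Our method gives only the Euler characteristic. It does not determine the individual groups $H_i(\cK)$, nor the pairs $(m,n)$ for which the higher ones vanish.
\end{Remark}

\begin{thebibliography}{BMCPR13}

\bibitem[BG12]{BG}
J.~Bouttier and E.~Guitter.
Planar maps and continued fractions.
\emph{Comm. Math. Phys.}, 309:623--662, 2012.

\bibitem[BMCPR13]{BCP}
M.~Bousquet-M\'elou, G.~Chapuy, and L.-F. Pr\'eville-Ratelle.
The representation of the symmetric group on $m$-Tamari intervals.
\emph{Adv. Math.}, 247:309--342, 2013.

\bibitem[BMFPR11]{BFP}
M.~Bousquet-M\'elou, \'E.~Fusy, and L.-F. Pr\'eville-Ratelle.
The number of intervals in the $m$-Tamari lattices.
\emph{Electron. J. Combin.}, 18(2):Paper 31, 2011.

\bibitem[BPR12]{BPR}
F.~Bergeron and L.-F. Pr\'eville-Ratelle.
Higher trivariate diagonal harmonics via generalized Tamari posets.
\emph{J. Comb.}, 3(3):317--341, 2012.

\bibitem[CDG$^+$26]{Stable}
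H.~Chau, S.~Daugherty, S.~Grate, M.~Haiman, J.~C. Mart\'inez Mori, and A.~Pun.
The stable Tamari lattice.
arXiv:2610.39257, 2026.

\bibitem[Cha07]{Chap}
F.~Chapoton.
Sur le nombre d'intervalles dans les treillis de Tamari.
\emph{S\'em. Lothar. Combin.}, 55:Art. B55f, 2005/07.

\bibitem[CK18]{CK}
Y.~Cao and M.~Kool.
Zero-dimensional Donaldson--Thomas invariants of Calabi--Yau 4-folds.
\emph{Adv. Math.}, 338:601--648, 2018.

\bibitem[CM18]{CM18}
E.~Carlsson and A.~Mellit.
A proof of the shuffle conjecture.
\emph{J. Amer. Math. Soc.}, 31:661--697, 2018.

\bibitem[CM25]{CM25}
E.~Carlsson and A.~Mellit.
A combinatorial formula for the nabla operator.
\emph{Compos. Math.}, 161, 2025.

\bibitem[Erc26]{Ercan}
E.~Ercan.
Counterexamples to Haiman's conjectures in every dimension greater than two.
arXiv:2611.41207, 2026.

\bibitem[FG98]{FG}
S.~Fomin and C.~Greene.
Noncommutative Schur functions and their applications.
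\emph{Discrete Math.}, 193:179--200, 1998.

\bibitem[GHT99]{GHT}
A.~M. Garsia, M.~Haiman, and G.~Tesler.
Explicit plethystic formulas for Macdonald $q,t$-Kostka coefficients.
\emph{S\'em. Lothar. Combin.}, 42:Art. B42m, 1999.

\bibitem[Hai94]{Hai94}
M.~Haiman.
Conjectures on the quotient ring by diagonal invariants.
\emph{J. Algebraic Combin.}, 3:17--76, 1994.

\bibitem[Hai98]{Hai98}
M.~Haiman.
$t,q$-Catalan numbers and the Hilbert scheme.
\emph{Discrete Math.}, 193:201--224, 1998.

\bibitem[Hai02]{Hai02}
M.~Haiman.
Vanishing theorems and character formulas for the Hilbert scheme of points in the plane.
\emph{Invent. Math.}, 149:371--407, 2002.

\bibitem[HHL$^+$05]{HHLRU}
J.~Haglund, M.~Haiman, N.~Loehr, J.~B. Remmel, and A.~Ulyanov.
A combinatorial formula for the character of the diagonal coinvariants.
\emph{Duke Math. J.}, 126:195--232, 2005.

\bibitem[Hu21]{Hu}
X.~Hu.
On singular Hilbert schemes of points: local structures and tautological sheaves.
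arXiv preprint, 2021.

\bibitem[JK21]{JK}
J.~Jelisiejew and H.~Keneshlou.
On construction of $k$-regular maps to Grassmannians via algebras of socle dimension two.
arXiv preprint, 2021.

\bibitem[LMP26]{LMP}
L.~Le Mogne and V.~Pons.
Deficit and $(q,t)$-symmetry in triangular partitions.
arXiv:2604.00245, 2026.

\bibitem[Mel21]{Mel}
A.~Mellit.
Toric braids and $(m,n)$-parking functions.
\emph{Duke Math. J.}, 170:4123--4169, 2021.

\bibitem[Oko17]{Oko}
A.~Okounkov.
Lectures on K-theoretic computations in enumerative geometry.
In \emph{Geometry of moduli spaces and representation theory}, IAS/Park City Math. Ser. 24. Amer. Math. Soc., 2017.

\bibitem[Pon19]{Pons}
V.~Pons.
The Rise-Contact involution on Tamari intervals.
\emph{Electron. J. Combin.}, 26(2):Paper 2.32, 2019.
Statements are numbered as in arXiv:1802.08335.

\end{thebibliography}

\end{document}
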